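\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Lipschitz threshold for critical norm blow-up]
{The Lipschitz threshold for critical norm blow-up in a supercritical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the question of Brezis and Cazenave whether the scaling critical Lebesgue norm of a solution of $u_t=\Delta u+|u|^{p-1}u$ in a bounded domain tends to infinity at a finite blow-up time. For all $n\ge3$ and $p>(n+2)/(n-2)$, we prove that it does in every Lipschitz domain. The Lipschitz condition is optimal among H\"older conditions: for each $\alpha<1$, there is a $C^{0,\alpha}$ domain in which a positive solution blows up with bounded critical norm.
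\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $\Omega\subset\R^n$ be a bounded domain and let $p>1$. This paper concerns the Dirichlet problem
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&u_t=\Delta u+|u|^{p-1}u, &&x\in\Omega,\ t>0,\\
&u(x,t)=0, &&x\in\partial\Omega,\ t>0,\\
&u(x,0)=u_0(x), &&x\in\Omega.
\end{aligned}
\right.
\end{equation}
The transformation $u\mapsto\lambda^{2/(p-1)}u(\lambda x,\lambda^2t)$ preserves the equation and the norm of $L^{q_c}$, where $q_c:=n(p-1)/2$. If $q_c>1$, each $u_0\in L^{q_c}(\Omega)$ generates a solution on a maximal interval $[0,T)$, and its $L^\infty$ norm diverges when $T<\infty$, see \cite{BC96}. Brezis and Cazenave \cite[Open problem 7]{BC96} asked the following for smooth bounded domains, see also \cite[OP 2.1]{QS19}.

\begin{problem}
Does $T<\infty$ imply
\begin{equation}\label{eq:CNB}\tag{CNB}
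\lim_{t\to T}\|u(\cdot,t)\|_{L^{q_c}(\Omega)}=\infty\,?
\end{equation}
\end{problem}

Mizoguchi and Souplet \cite{MS19} proved \eqref{eq:CNB} for type I blow-up, that is, when $(T-t)^{1/(p-1)}\|u(\cdot,t)\|_\infty$ stays bounded. Any other blow-up is called type II. Below the Sobolev exponent $p_S:=(n+2)/(n-2)$, every blow-up in a smooth domain is of type I, see \cite{GK87,MTZ25}. For $p=p_S$ and the whole space, \eqref{eq:CNB} holds exactly when $n\ge6$, see \cite{MTZ26} and the counterexamples cited there.

For $p>p_S$, Miura and Takahashi \cite{MT22} showed that the critical norm is unbounded if $\Omega$ is of class $C^{2+\alpha}$. In the whole space they later obtained the full limit \cite{MT23}, and, with Barker, a quantitative version \cite{BMT24}. For smooth domains, the full limit is described as very likely in \cite{MT23} but is not proved there. All three papers rely on the monotonicity of the Giga--Kohn energy, whose boundary term is controlled through the smoothness of $\partial\Omega$. They leave open whether the boundary plays any real role in the Problem.

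\subsection{Main theorems}
We answer the Problem for $p>p_S$ and show that the answer changes at Lipschitz regularity. The first theorem needs no assumption on the sign, the symmetry or the type of blow-up.

\begin{theorem}\label{th:lip}
Let $n\ge3$, $p>p_S$ and $\Omega$ be a bounded Lipschitz domain. If $u_0\in L^{q_c}(\Omega)$ and $T<\infty$, then \eqref{eq:CNB} holds.
\end{theorem}

To state the second theorem, we write $x=(x',z)\in\R^{n-1}\times\R$ and set
\[
m:=\frac2{p-1},\qquad a:=n-2-2m .
\]
Note that $a>0$ if and only if $p>p_S$.

\begin{theorem}\label{th:cusp}
Let $n\ge3$, $p>p_S$ and $1<\beta<1+4m/(2a+1)$. Let $\Omega$ be a bounded domain which is rotationally symmetric about the $z$-axis and satisfies
\begin{equation}\label{eq:cusp}
\Omega\cap B_1=\{x\in B_1;\ z>-|x'|^{1/\beta}\}.
\end{equation}
Then there is a nonnegative $u_0\in C_0^\infty(\Omega)$ such that $T<\infty$ and
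\[
\sup_{0<t<T}\|u(\cdot,t)\|_{L^{q_c}(\Omega)}<\infty .
\]
The origin is the only blow-up point, and for $t$ close to $T$,
\[
C^{-1}(T-t)^{-\frac\beta{p-1}}\le\|u(\cdot,t)\|_{L^\infty(\Omega)}\le C(T-t)^{-\frac\beta{p-1}}.
\]
\end{theorem}

One may take for $\Omega$ a topological ball whose boundary is smooth except at the tip of the inward spine \eqref{eq:cusp}. This boundary is of class $C^{0,1/\beta}$, and $\beta$ can be arbitrarily close to $1$. Hence no H\"older condition of exponent less than $1$ guarantees even the unboundedness of the critical norm. To our knowledge, these are the first blow-up solutions of \eqref{eq:main} with bounded critical norm for any $p>p_S$.

We comment on the proofs. As in \cite{ESS03,Se12,MT22,MT23}, Theorem \ref{th:lip} is proved by rescaling, backward uniqueness and unique continuation. Since the Giga--Kohn energy is not known to be quasi-monotone in a Lipschitz domain, two steps require new arguments.

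(i) \emph{Compactness.} We bound the local energy by the critical norm at a single earlier time, in an arbitrary open set. We subtract the solution of a truncated equation, in the spirit of the splitting in \cite{Se12}, and apply the concavity method of Levine \cite{Le73} to the remainder.

(ii) \emph{$\eps$-regularity.} In a Lipschitz domain, the boundary term of the Pohozaev identity is a measure controlled by the energy and the dissipation. We treat it as a force in an elliptic monotonicity formula of Pacard's type \cite{Pa93}. A covering argument modeled on Michael and Simon \cite{MiS73} shows that the set where this force matters carries a negligible part of the nonlinear energy.

In Theorem \ref{th:cusp}, the solution is close to a ring-shaped steady state around the spine. The energy of a ring of radius $\rho$ is proportional to $\rho^a$. Since $a>0$, the ring slides toward the tip, which it reaches in finite time. We control this motion by an almost monotone weighted energy, and we eliminate the unstable direction by shooting between the two potential wells of Payne and Sattinger \cite{PS75}. Uniqueness and nondegeneracy of the ring are not needed. Related steady states in cylindrical shells were found by Clapp and Szulkin \cite{CS13}.

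\begin{remark}[Class of solutions]
Solutions are mild solutions for the Dirichlet heat semigroup $e^{t\Delta_\Omega}$, extended by zero outside $\Omega$. They are classical in $\Omega\times(0,T)$. On compact subintervals of $(0,T)$, the functions $u$ and $u_t$ are bounded and $u\in H^1_t(H^1_0(\Omega))$. This holds in any bounded open set.
\end{remark}

\begin{remark}[Type II blow-up]
Radial type II blow-up in a ball is impossible between $p_S$ and the Joseph--Lundgren exponent \cite{MM04}. In that range, nonradial examples are known for $p=(n+1)/(n-3)$, $n\ge7$ \cite{dPMW21} and for $p=3$, $n\ge5$ \cite{dPMWZ26}. For type II blow-up at spatial infinity, see \cite{QS26} and the introduction of \cite{MTZ26}. Theorem \ref{th:cusp} gives type II blow-up at a finite point for every $p>p_S$, including $n=3$. It does not decide whether this can happen in smooth three-dimensional domains.
\end{remark}

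\begin{remark}[Rate]
Theorem \ref{th:lip} is qualitative. We do not obtain a rate as in \cite{BMT24}.
\end{remark}

\subsection{Organization of this paper}
Section \ref{sec:en} contains energy estimates valid in arbitrary open sets. In Section \ref{sec:eps}, we establish $\eps$-regularity in Lipschitz domains, and in Section \ref{sec:lip}, we prove Theorem \ref{th:lip}. In Section \ref{sec:cusp}, we study the weighted energy near the spine, and in Section \ref{sec:shoot}, we prove Theorem \ref{th:cusp}. The appendices treat backward uniqueness, small potentials and ground states.

\subsection{Notation}
We always assume $n\ge3$ and $p>p_S$, so that $q_c>p+1>2^*:=2n/(n-2)$. We write $u(t)=u(\cdot,t)$, $\|\cdot\|_q$ for the norm of $L^q(\R^n)$, and $e^{t\Delta}$ for the heat semigroup on $\R^n$. Integrals without a domain are over $\R^n$. Set
\[
e(u):=\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1},\qquad \omega(x):=e^{-|x|},
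\]
and define functions of $t$ by
\[
Y:=\int u^2\omega,\quad K:=\int|\nabla u|^2\omega,\quad P:=\int|u|^{p+1}\omega,\quad D:=\int u_t^2\omega,
\]
$E:=\int e(u)\omega$ and $N[u]:=Y+K+P+D$.

\section{Energy estimates}\label{sec:en}
In this section, all constants are independent of the bounded open set $\Omega$.

\subsection{Basic inequalities}
For Lipschitz functions $\psi(x)$, we have
\begin{align}
\frac d{dt}\int\psi e(u)&=-\int\psi u_t^2-\int u_t\nabla u\cdot\nabla\psi,\label{eq:ene}\\
\int\psi uu_t&=\int\psi(|u|^{p+1}-|\nabla u|^2)-\int u\nabla u\cdot\nabla\psi.\label{eq:mass}
\end{align}
The next lemma replaces the Pohozaev identity. A similar one-sided variation is used in \cite{RS15}.

\begin{lemma}\label{lem:poh}
Let $G\subset\R^n$ be open, and let $X$ be a smooth bounded vector field with bounded derivatives whose flow $\Phi_h$ maps $G$ into $G$ for small $h>0$. If $w\in H_0^1(G)$ and $\Delta w\in L^2(G)$, then
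\[
\int_G\Delta w\,X\cdot\nabla w\le\int_G\Big(\frac12|\nabla w|^2\dv X-\partial_iX_j\,\partial_iw\,\partial_jw\Big).
\]
\end{lemma}

\begin{proof}
Since $w_h:=w\circ\Phi_h^{-1}\in H_0^1(G)$, we have
\[
-\int_G\Delta w\,(w_h-w)=\int\nabla w\cdot\nabla(w_h-w)\le\frac12\big(\|\nabla w_h\|_2^2-\|\nabla w\|_2^2\big).
\]
Change variables on the right, divide by $h$ and let $h\to0$. The lemma follows because $(w_h-w)/h\to-X\cdot\nabla w$ in $L^2$.
\end{proof}

For a solution $u$ at a fixed time, define
\begin{equation}\label{eq:B}
\cB(X):=\int\big(e(u)\dv X-\partial_iX_j\,\partial_iu\,\partial_ju-u_t\,X\cdot\nabla u\big).
\end{equation}
By Lemma \ref{lem:poh}, $\cB(X)\ge0$ if the flow of $X$ maps $\Omega$ into itself for small positive times.

We use Levine's method \cite{Le73} in the following form.

\begin{lemma}\label{lem:lev}
There exists $L=L(p)>2$ with the following property. Let $w$ be an $H^1$ curve in a Hilbert space, defined on $[0,Lt_0]$. Set $y(t):=\|w(t)\|^2$ and $H(t):=\int_0^t\|w_t\|^2$. If $y'\ge(p+3)H$ on $(t_0,Lt_0)$, then $t_0H(t_0)\le Ly(0)$.
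\end{lemma}

\begin{proof}
Suppose that $t_0H(t_0)>Ly(0)$. Then $y\le4t_0H(t_0)$ on $[0,t_0]$. Moreover, $y$ increases on $[t_0,Lt_0]$ and $y(2t_0)\ge4t_0H(t_0)$. Hence $I(t):=\int_0^ty$ satisfies $I\le2t_0I'$ at $t=2t_0$. The Cauchy--Schwarz inequality gives $(y-y(0))^2\le4IH$. For $t\ge2t_0$ and large $L$, it follows that
\[
II''\ge\frac{p+3}4\Big(1-\frac1{4L}\Big)^2(I')^2\ge(1+c)(I')^2,\qquad c:=\frac{p-1}8 .
\]
Thus $I^{-c}$ is positive and concave on $[2t_0,Lt_0]$, and its logarithmic derivative at $2t_0$ is at most $-c/(2t_0)$. This is impossible if $L>2+2/c$.
\end{proof}

\begin{proposition}\label{pro:fwd}
Let $u$ be a solution on an open time interval containing $[s,t_*)$, where $t_*-s\le2$. Then, for $0<\delta<t_*-s$,
\[
\sup_{[s,t_*-\delta]}(Y+E_+)+\int_s^{t_*-\delta}N[u]\,dt\le C_\delta\,(Y+K)(s).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:mass}, $|Y'/2+K-P|\le\sqrt{YK}$. Since also $|Y'|\le2\sqrt{YD}$, we get
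\begin{equation}\label{eq:Y}
\frac{Y'}2\ge-(p+1)E+\frac{p-1}4K-CY,\qquad P\le C\big(E_++Y+\sqrt{YD}\big).
\end{equation}
Let $s=0$, $Z:=(Y+K)(0)$, $H:=\int_0^tD$ and $0<\eta<1$. From \eqref{eq:ene},
\[
E\le Z-(1-\eta)H+\eta^{-1}\int_0^tK,\qquad\text{while}\qquad Y\le2Z+2tH .
\]
Integrating the first inequality in \eqref{eq:Y}, we obtain $\int_0^tK\le C(Z+tH)$ for $t\le t_1:=c\eta^2$, where $c=c(p)$ is small. For such $t$,
\[
E\le C_\eta Z-(1-2\eta)H,\qquad Y'\ge2(p+1)(1-3\eta)H-C_\eta Z .
\]
Fix $\eta$ with $2(p+1)(1-3\eta)>p+3$, and set $t_0:=\min\{t_1,\delta/2\}/L$. Either $H(t_0)\le CZ$, or Lemma \ref{lem:lev} applies in $L^2(\omega\,dx)$. In both cases $H(t_0)\le C_\delta Z$, which gives the desired estimate on $[0,t_0]$. We restart at a time in $[t_0/2,t_0]$ at which $Y+K\le C_\delta Z$, and repeat at most $4/t_0$ times.
\end{proof}

\subsection{Solutions with critical initial bound}
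Here $u$ is a solution on an open time interval containing $[0,1)$, and
\begin{equation}\label{eq:M}
\|u(0)\|_{q_c}\le M .
\end{equation}
For a small $\eps=\eps(n,p,M)>0$, we split the nonlinearity into
\[
f_1(u,t):=\min\{|u|^{p-1},\eps/t\}\,u,\qquad f_2(u,t):=(|u|^{p-1}-\eps/t)_+\,u .
\]
Let $v$ solve $v_t=\Delta_\Omega v+f_1(v,t)$ with $v(0)=u(0)$, and set $w:=u-v$. Then $w=0$ for small $t$. Since $f_1(\cdot,t)$ has Lipschitz constant $p\eps/t$, the function $v$ exists for all $t>0$.

\begin{proposition}\label{pro:split}
There is $C=C(n,p,M)$ such that, for $0<t<1/L$,
\[
\|v(t)\|_{q_c}+t\|v_t(t)\|_{q_c}\le C,\qquad \|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\,ds\le Ct^{1+\frac a2}.
\]
\end{proposition}

\begin{proof}
Since $|f_1(v,t)|\le\sqrt{\eps/t}\,|v|^{(p+1)/2}$,
\begin{equation}\label{eq:duh}
|v(t)-e^{t\Delta_\Omega}u(0)|\le\sqrt\eps\int_0^ts^{-\frac12}e^{(t-s)\Delta}|v(s)|^{\frac{p+1}2}ds .
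\end{equation}
The norm of $e^{t\Delta}$ from $L^{2q_c/(p+1)}$ to $L^{q_c}$ is $Ct^{-1/2}$. So the right-hand side has $L^{q_c}$ norm at most $C_0\sqrt\eps\sup_{s<t}\|v(s)\|_{q_c}^{(p+1)/2}$. We require
\begin{equation}\label{eq:epsM}
C_0\sqrt\eps\,(2M)^{(p-1)/2}\le1/4 .
\end{equation}
Then $\|v(t)\|_{q_c}\le2M$ for all $t$, by continuity. With $g(t):=f_1(v(t),t)$,
\[
v_t(t)=\Delta_\Omega e^{\frac t2\Delta_\Omega}v(t/2)+e^{\frac t2\Delta_\Omega}g(t/2)+\int_{t/2}^te^{(t-s)\Delta_\Omega}g_s\,ds .
\]
Here $|g_s|\le p\eps|v_s|/s+\eps|v|/s^2$. As for every symmetric sub-Markov semigroup, $t\Delta_\Omega e^{t\Delta_\Omega}$ is bounded on $L^{q_c}$ by a constant depending only on $q_c$. Hence $t\|v_t\|_{q_c}\le CM+C\eps\sup_{s\le t}s\|v_s\|_{q_c}$, and the estimate for $v$ follows for all $t>0$.

Set $y:=\|w\|_2^2$ and $H:=\int_0^t\|w_t\|_2^2$, so that $y\le tH$. Let
\[
F_2(u,t):=\int_0^uf_2(\tau,t)\,d\tau,\quad \Pi:=\int uf_2(u,t),\quad \cF:=\frac12\|\nabla w\|_2^2-\int F_2(u,t).
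\]
We have $\partial_tF_2\ge0$ and $(p+1)F_2\le uf_2$. Let $\eta=\eta(n,p)$ be small and require $p\eps\le\eta$. Then $|w_t-\Delta w-f_2(u,t)|\le\eta|w|/t$. In the rest of the proof, $c$ and $C$ depend only on $n$ and $p$, while $C_1$ may also depend on $M$, $\eta$ and $\eps$.

Put $b:=|v|+t|v_t|$. Where $b>\eta|u|$ and $f_2\ne0$, we have $b\ge\eta(\eps/t)^{m/2}$, and so $|f_2|b\le C_1b^{p+1}\le C_1t^{a/2}b^{q_c}$. Here we used $m(q_c-p-1)=a$. Therefore
\[
\int|f_2(u,t)|\,b\le\eta\Pi+C_1t^{a/2}.
\]
Fix $\sigma$ with $(p+3)/2<\sigma<p+1$. Multiplying the equation for $w$ by $w$ and by $w_t$, we obtain
\begin{align}
y'/2&\ge-\sigma\cF+c(\|\nabla w\|_2^2+\Pi)-\eta H-C_1t^{a/2},\label{eq:y1}\\
\cF'&\le-(1-\eta)H'+\eta(H+\Pi)/t+C_1t^{a/2-1}.\notag
\end{align}
Since $y'/2\le H+tH'$, we can eliminate $\Pi$:
\[
\cF'\le-(1-C\eta)H'+C\eta(\cF_++H)/t+C_1t^{a/2-1}.
\]
Let $\overline H(t):=\sup_{s\le t}(t/s)^{a/2}H(s)$. Recall that $\cF=0$ for small $t$. If $C\eta<\min\{1,a/4\}$, Gronwall's inequality gives $\cF_+\le C\eta\overline H+C_1t^{a/2}$. One more integration gives $\cF\le-H+C\eta\overline H+C_1t^{a/2}$. By \eqref{eq:y1},
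\begin{equation}\label{eq:y2}
y'\ge2\sigma H+c\|\nabla w\|_2^2-C\eta\overline H-C_1t^{a/2}.
\end{equation}

Suppose that $H(t)=At^{a/2}$ holds for the first time at $t_0\in(0,1/L)$. On $[t_0,Lt_0]$, both $\overline H$ and $At^{a/2}$ are at most $L^{a/2}H$. If $\eta$ is small and $A$ is large, \eqref{eq:y2} gives $y'\ge(p+3)H$ there. This contradicts Lemma \ref{lem:lev}, because $y(0)=0$. Thus $H\le At^{a/2}$ for $t<1/L$. The estimate for $w$ follows from $y\le tH$ and \eqref{eq:y2}.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $u_k$ be solutions as above, in bounded open sets $\Omega_k$, satisfying \eqref{eq:M}. For each $0<\delta<1/2$, the integrals $\int_\delta^{1-\delta}N[u_k]\,dt$ are bounded. They tend to $0$ if $u_k(0)\rightharpoonup0$ in $L^{q_c}(\R^n)$.
\end{lemma}

\begin{proof}
Write $u_k=v_k+w_k$. The equation for $v_k$ gives
\begin{equation}\label{eq:cacv}
\int|\nabla v_k|^2\omega\le C\int\big(t^{-1}v_k^2+|v_k||\partial_tv_k|\big)\omega\qquad(0<t<1).
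\end{equation}
The boundedness now follows from Propositions \ref{pro:split} and \ref{pro:fwd}.

Assume $u_k(0)\rightharpoonup0$. Along a subsequence, $v_k\to V$ in $L^2_\loc(\R^n\times(0,1))$. For $\varphi\in C_0^\infty(\R^n)$ and $t>0$, the functions $e^{t\Delta_{\Omega_k}}\varphi$ are bounded in $H^1$ and dominated by $e^{t\Delta}|\varphi|$. They are therefore precompact in the dual of $L^{q_c}$, and so $e^{t\Delta_{\Omega_k}}u_k(0)\rightharpoonup0$. Passing to the weak limit in \eqref{eq:duh} and using \eqref{eq:epsM}, we find $\|V\|_{L^\infty L^{q_c}}\le\frac14\|V\|_{L^\infty L^{q_c}}$. Hence $V=0$.

By \eqref{eq:cacv} and Proposition \ref{pro:split}, the mean of $Y+K$ for $u_k$ over $[\tau,2\tau]$ is at most $C\tau^{a/2}+o(1)$ for each small $\tau$. We apply Proposition \ref{pro:fwd}, let $k\to\infty$, and then let $\tau\to0$.
\end{proof}

\section{$\eps$-regularity}\label{sec:eps}
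All sufficiently large dilates of a bounded Lipschitz domain satisfy the following condition, with one fixed aperture.
\begin{itemize}
\item[(C)] For each $x_0\in\R^n$, there is a closed convex circular cone $\Gamma$ of this aperture such that $x+h\in\Omega$ whenever $x\in\Omega\cap B_1(x_0)$ and $h\in\Gamma\cap B_1$.
\end{itemize}
In this section we assume (C), and constants depend only on $n$, $p$ and the aperture. Define the scaling invariant quantity
\[
\Theta(x_0,t_0,r):=r^{-a-2}\int_{t_0-2r^2}^{t_0-r^2}\int\big(|\nabla u|^2+r^{-2}u^2\big)e^{-|x-x_0|/r}\,dxdt .
\]

\begin{theorem}\label{th:eps}
There exist $\eps_0,C>0$ such that the following holds. If $0<r\le1$, $u$ is a solution on $(t_0-2r^2,t_0)$ and $\Theta(x_0,t_0,r)\le\eps_0$, then
\[
|u|\le Cr^{-m}\quad\text{in }B_{r/2}(x_0)\times(t_0-r^2/8,t_0).
\]
\end{theorem}

The main point is that small energy makes the nonlinear term negligible.

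\begin{lemma}\label{lem:MS}
For each $\eta>0$, there is $\eps>0$ such that $\int|u|^{p+1}\omega^2\le\eta N[u]$ at every time at which $N[u]\le\eps$.
\end{lemma}

\begin{proof}
Let $X\in C_0^\infty(B_{1/2}(x_0);\R^n)$ satisfy $|X|\le1$. Let $\mathbf e$ be the axis of $\Gamma$, and let $0\le\varphi\in C_0^\infty(B_1(x_0))$ equal $1$ on $B_{1/2}(x_0)$. The fields $C\varphi\mathbf e\pm X$ take values in $\Gamma$. Hence
\[
|\cB(X)|\le C\cB(\varphi\mathbf e)\le C\int_{B_1(x_0)}(|\nabla u|^2+|u|^{p+1}+u_t^2).
\]
Thus $\cB$ is a vector measure, and $\nu:=|\cB|+u_t^2dx$ satisfies $\int\omega\,d\nu\le CN[u]$.

Fix large $R$ and $\Lambda$. Below, $o(1)$ tends to $0$ as $\eps\to0$, uniformly in $x_0\in B_R$. Let
\[
r_0=r_0(x_0):=\sup\{r\in[0,1];\ \nu(\overline{B_r(x_0)})\ge\Lambda r^a\},
\]
so that $r_0=o(1)$. Taking $x_0$ as the origin, set $G:=s^{-n/2}e^{-|x|^2/4s}$ and
\[
h(s):=s^m\int u^2G,\quad \Pi(s):=s^{m+1}\int|u|^{p+1}G,\quad \cF(s):=s^{m+1}\int e(u)G+\frac m4h .
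\]
We have $\partial_sG=-\dv X$ with $X:=xG/(2s)$. Put $Z:=(mu+x\cdot\nabla u)/(2s)$. From \eqref{eq:B}, and from \eqref{eq:mass} with $\psi=G$, we compute
\begin{align*}
\cF'&=s^{m+1}\Big(\int(Z^2-u_tZ)G-\cB(X)\Big),\\
sh'&=4\cF-\frac{2(p-1)}{p+1}\Pi+2s^{m+1}\int uu_tG .
\end{align*}
For $r_0^2<s\le1$, the definition of $r_0$ gives
\[
s^{-a/2}\int e^{-|x|^2/8s}d\nu\le\varrho(s):=C\min\{\Lambda,\ o(1)s^{-a/2}\}.
\]
Since $m+1-n/2=-a/2$, we obtain $\cF'\ge-Cs^{-1/2}\varrho(s)$. As $\cF(1)=o(1)$ and $\int_0^1s^{-1/2}\varrho=o(1)$, it follows that $\cF\le o(1)$ on $(r_0^2,1]$. The last term in the formula for $sh'$ is at most $2(s\varrho h)^{1/2}=o(1)h^{1/2}$, and $\Pi\ge ch^{(p+1)/2}$. Therefore
\begin{equation}\label{eq:ode}
sh'+ch^{\frac{p+1}2}+c\Pi\le o(1)\qquad(r_0^2<s\le1).
\end{equation}

If $r_0>0$, then \eqref{eq:ode} implies $h\le C$ for $s\ge2r_0^2$, with $C=C(n,p)$. Integrating \eqref{eq:ode} against $ds/s$ over $[25r_0^2,50r_0^2]$ yields
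\[
\int_{B_{5r_0}(x_0)}|u|^{p+1}\le Cr_0^a\le C\Lambda^{-1}\nu(\overline{B_{r_0}(x_0)}).
\]
By Vitali's lemma, the points of $B_R$ with $r_0>0$ are covered by a countable union $S$ of closed balls such that $\int_S|u|^{p+1}\omega\le C\Lambda^{-1}N[u]$.

If $r_0=0$, then $h(0+)=0$ because $u$ is bounded, and \eqref{eq:ode} gives $h=o(1)$ on $(0,1]$. Integrating again, we get $\int_{B_r(x_0)}|u|^{p+1}\le o(1)r^a$ for $r\le1$. Hence $V:=|u|^{p-1}\chi_{B_R\setminus S}$ satisfies
\[
A^{1+m}:=\sup_{x,r}\,r^{2(1+m)-n}\int_{B_r(x)}V^{1+m}=o(1).
\]
Since $1<1+m<n/2$, the Fefferman--Phong inequality \cite{Fe83} states that $\int V\varphi^2\le CA\|\nabla\varphi\|_2^2$ for $\varphi\in H^1(\R^n)$. Taking $\varphi=u\omega$, we conclude that
\[
\int|u|^{p+1}\omega^2\le\big(e^{-R}+C\Lambda^{-1}+o(1)\big)N[u].\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:decay}
There are $\vartheta\in(0,1/2)$ and $\eps'>0$ such that $\Theta(x_0,t_0,r)\le\eps'$ and $r\le1$ imply $\Theta(x_0,t_0,\vartheta r)\le\Theta(x_0,t_0,r)/2$.
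\end{lemma}

\begin{proof}
Let $(x_0,t_0,r)=(0,0,1)$ and $\Theta:=\Theta(0,0,1)$. By Proposition \ref{pro:fwd}, $Y(-1)\le C\Theta$, and $\sup(Y+E_+)+\int N[u]\le C_\vartheta\Theta$ on $[-1,-\vartheta^2]$. We claim that, for fixed $\vartheta$,
\begin{equation}\label{eq:small}
\int_{-1}^{-\vartheta^2}\int|u|^{p+1}\omega^2=o(\Theta)\qquad(\Theta\to0).
\end{equation}
By Lemma \ref{lem:MS}, the times with $N[u]\le\eps$ contribute at most $C_\vartheta\eta\Theta$. The other times have measure at most $C_\vartheta\Theta/\eps$. By \eqref{eq:Y} and the Cauchy--Schwarz inequality, they contribute at most $C_\vartheta\Theta(\Theta/\eps)^{1/2}$. This proves \eqref{eq:small}.

The function $h:=e^{(t+1)\Delta}|u(-1)|$ satisfies $h^2\le C\Theta e^{|x|}$ for $-1/2\le t\le0$. Test the equation for $\pm u-h$ with $(\pm u-h)_+\omega^2$. Gronwall's inequality and \eqref{eq:small} give $\int(|u|-h)_+^2\omega^2=o(\Theta)$ on $[-1,-\vartheta^2]$. Hence
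\[
\int u^2e^{-|x|/\vartheta}\le C\vartheta^n\Theta+o(\Theta)\qquad(-2\vartheta^2\le t\le-\vartheta^2).
\]
Now \eqref{eq:mass} with $\psi=e^{-|x|/\vartheta}$ and \eqref{eq:small} yield $\Theta(0,0,\vartheta)\le C\vartheta^{2m}\Theta+o(\Theta)$. We choose $\vartheta$ first and then $\eps'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:eps}]
Let $(x_0,t_0,r)=(0,0,1)$. We have
\begin{equation}\label{eq:all}
\Theta(x_1,t_1,r_1)\le C\eps_0\quad\text{for }|x_1|\le1,\ -1/4\le t_1<0,\ 0<r_1\le1/2 .
\end{equation}
Indeed, this follows from Proposition \ref{pro:fwd} for $r_1\ge\vartheta/2$, and then from Lemma \ref{lem:decay} for smaller $r_1$.

Set $d:=\min\{1-|x|,\sqrt{t+1/4}\}$ and fix $t'\in(-1/4,0)$. Choose $(x_1,t_1)$ at which $d^m|u|$ is at least half of its supremum over $B_1\times(-1/4,t']$. Let $\lambda:=|u(x_1,t_1)|^{-1/m}$. It suffices to show that $\lambda>d(x_1,t_1)/4$.

If not, then $|u|\le C\lambda^{-m}$ in $B_\lambda(x_1)\times(t_1-\lambda^2,t_1]$. For $0<\tau<\lambda^2$, compare $|u|$ in $B_\lambda(x_1)\times(t_1-\tau,t_1]$ with
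\[
e^{(t-t_1+\tau)\Delta}|u(t_1-\tau)|+C\lambda^{-m-2}\big(|x-x_1|^2+C(t-t_1+\tau)\big).
\]
This gives $(e^{\tau\Delta}|u(t_1-\tau)|)(x_1)\ge\lambda^{-m}/2$ for $\tau\le2c^2\lambda^2$, with a small constant $c$. By the Cauchy--Schwarz inequality, $\Theta(x_1,t_1,c\lambda)$ is bounded below by a positive constant. This contradicts \eqref{eq:all} if $\eps_0$ is small.
\end{proof}

\section{Proof of critical norm blow-up}\label{sec:lip}

\begin{proof}[Proof of Theorem \ref{th:lip}]
Suppose that $\|u(t_k)\|_{q_c}\le M$ for some $t_k\to T$. Let $x_*\in\overline\Omega$ be a blow-up point, and set
\[
\lambda_k:=\sqrt{T-t_k},\qquad u_k(x,t):=\lambda_k^mu(x_*+\lambda_kx,\ t_k+\lambda_k^2t).
\]
For large $k$, the rescaled domains satisfy (C). After a rotation and passage to a subsequence, they converge locally to a set $G$, which is $\R^n$ or a Lipschitz epigraph $\{z>f(x')\}$. By Lemma \ref{lem:weak}, $u_k$ is bounded in $H^1_\loc\cap L^{p+1}_\loc$ on $\R^n\times(0,1)$. We may assume that $u_k\to U$ in $L^2_\loc\cap L^p_\loc$ and that $u_k(0)\rightharpoonup U_0$ in $L^{q_c}$. The limit $U$ solves the equation in $G\times(0,1)$ in the sense of distributions and vanishes outside $G$.

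\emph{Step 1: the far field.} For each $0<\delta<1/2$,
\[
\lim_{|x_0|\to\infty}\limsup_{k\to\infty}\int_{\delta/4}^{1-\delta/4}N[u_k(\cdot+x_0)]\,dt=0 .
\]
Otherwise, since translates of $U_0$ tend weakly to $0$, a diagonal sequence of translates of $u_k$ would contradict Lemma \ref{lem:weak}. Apply Theorem \ref{th:eps} with $r^2=\delta/4$ and $\delta\le t_0\le1$. We obtain $R$ such that, for $|x_0|\ge R$ and large $k$, we have $|u_k|\le C_\delta$ in $B_{r/2}(x_0)\times(\delta,1)$.

By interior estimates, $u_k\to U$ locally uniformly in $(G\setminus\overline{B_R})\times(\delta,1]$. By Fatou's lemma, $u^*:=\liminf_j|u(t_j)|$ belongs to $L^{q_c}$. In the far field, $|u_k(x,1)|=\lambda_k^mu^*(x_*+\lambda_kx)$, which tends to $0$ in $L^{q_c}_\loc$. Hence $U(1)=0$ in $G\setminus\overline{B_R}$. Since $\delta$ is arbitrary, Lemma \ref{lem:BU} shows that $U$ vanishes on an open subset of $G\times(0,1)$ which meets every time slice.

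\emph{Step 2: the singular set.} Let $\Sigma$ be the set of points of $G\times(0,1)$ near which $U$ is unbounded. If $(x_1,t_1)\in\Sigma$ and $r$ is small, Theorem \ref{th:eps} implies that $u_k$ satisfies $\Theta(x_1,t_1+r^2/16,r)>\eps_0$ for all large $k$. By H\"older's inequality,
\[
\int_{t_1-2r^2}^{t_1}\int(|\nabla u_k|^2+|u_k|^{p+1})e^{-|x-x_1|/r}\ge cr^{a+2}.
\]
Sum this over a family of points in a compact subset of $\Sigma$ which is $r$-separated in the parabolic distance. By Lemma \ref{lem:weak}, the family has at most $Cr^{-a-2}$ members. Thus the number of balls of radius $r$ needed to cover the slice at time $t$ has integral in $t$ at most $Cr^{-a}$. By Fatou's lemma, almost every slice $\Sigma_t$ has locally finite $a$-dimensional Hausdorff measure. Since $a<n-2$, the open set $G\setminus\Sigma_t$ is connected.

\emph{Step 3: conclusion.} We use unique continuation \cite[Theorem 1.1]{SS87}: if a solution of $U_t-\Delta U=VU$ in an open set, with $V$ locally bounded, vanishes on an open subset, then it vanishes on every component of a time slice that meets this subset. Applied outside $\Sigma$, it gives $U=0$ a.e.

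For $\varphi\in C_0^\infty(G)$, Proposition \ref{pro:split} and the equation for $v_k$ give $|\int(u_k(t)-u_k(0))\varphi|\le C_\varphi t^{1/2}$ for small $t$ and large $k$. Hence $U_0=0$. By Lemma \ref{lem:weak}, the quantity $\Theta(0,1,1/2)$ for $u_k$ tends to $0$. Theorem \ref{th:eps} shows that $x_*$ is not a blow-up point, a contradiction.
\end{proof}

\section{Localized weighted energy near the spine}\label{sec:cusp}
From now on, $\Omega$ and $\beta$ are as in Theorem \ref{th:cusp}. At height $z<0$, the spine has radius $|z|^\beta$.

\subsection{Setting}
Let $\cV$ be the space of axisymmetric functions in $\dot H^1(\R^n)$ which vanish on the cylinder $\{|x'|\le1\}$. Set
\begin{gather*}
J(W):=\int e(W),\qquad I(W):=\int(|\nabla W|^2-|W|^{p+1}),\\
e_0:=\inf\{J(W);\ 0\ne W\in\cV,\ I(W)=0\},
\end{gather*}
and let $\cG$ be the set of nonnegative minimizers. By Lemma \ref{lem:gs}, $e_0>0$, and $\cG$ is nonempty and compact in $\dot H^1\cap L^{q_c}$ up to vertical translations. Fix $W\in\cG$ such that $\{z=0\}$ bisects the measure $W^{q_c}dx$.

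We use three small parameters $\eps$, $\gamma$ and $\ell_0$, each of which is small depending on the earlier choices. Take an axisymmetric $0\le W_\gamma\in C_0^\infty(\{|x'|>1\})$ such that $\|\nabla(W_\gamma-W)\|_2\le\gamma^2$ and $\{z=0\}$ is the only horizontal plane bisecting $W_\gamma^{q_c}dx$. We consider the initial data
\[
u_0(x):=\lambda\,\ell_0^{-\beta m}\,W_\gamma\big(\ell_0^{-\beta}(x',z+\ell_0)\big),\qquad|\lambda-1|\le\mu:=\frac{\eps}{4\|W\|_{q_c}} .
\]
They belong to $C_0^\infty(\Omega)$ when $\ell_0$ is small.

Let $\{z=-\ell(t)\}$ be the horizontal plane bisecting $u(t)^{q_c}dx$. Since $u>0$ in $\Omega$ for $t>0$, the function $\ell$ is well defined and continuous in $(t,\lambda)$. While $\ell>0$, set
\[
\xi:=(0,-\ell),\qquad\rho:=\ell^\beta,\qquad\theta:=\rho/\ell,\qquad\zeta_t(x):=\zeta(|x-\xi(t)|/\ell(t)),
\]
where $\zeta$ is a smooth cutoff function equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Define
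\begin{gather*}
\delta(t):=\dist_{L^{q_c}}\big(\rho^mu(\xi+\rho\,\cdot\,,t),\ \cG\big),\\
\cE(t):=\int|z|^{-a\beta}\zeta_t^2\,e(u),\qquad\cI(t):=\int|z|^{-a\beta}\zeta_t^2\,(|\nabla u|^2-u^{p+1}).
\end{gather*}
By the choice of the parameters,
\begin{equation}\label{eq:init}
\delta(0)\le\eps/2,\qquad|\cE(0)-J(\lambda W)|+|\cI(0)-I(\lambda W)|\le\gamma .
\end{equation}
Note that $J(\lambda W)\le e_0$, with equality only for $\lambda=1$.

We call $t_*\in[0,T)$ \emph{admissible} if $\ell>0$ on $[0,t_*]$ and, for all $0\le s\le t\le t_*$,
\begin{equation}\label{eq:adm}
\delta(t)\le\eps,\qquad\cE(t)\le2e_0,\qquad\Big|\frac{\ell(s)^2}{\ell(t)^2+2a\beta(t-s)}-1\Big|\le\frac1{100}.
\end{equation}
All times in this section are admissible, and constants depend only on $n$, $p$ and $\beta$. Put $c_0:=1/(200a\beta)$. By \eqref{eq:adm}, $\xi$ moves by at most $\ell/50$ during a time $c_0\ell^2$.

Set $\kappa:=a/2+1/4$, and define $r\in(1,2)$ by $n/r=n/2+5/4=\kappa+m+2$. By the assumption on $\beta$, we can fix $q\in(q_c,\infty)$ with
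\begin{equation}\label{eq:q}
(\beta-1)\kappa<m-n/q .
\end{equation}
Let $\eps_1$ be a small constant, in particular as in Lemma \ref{lem:pot}. Because of the bisecting property and $\delta\le\eps$, the rescaled solution is $\eps$-close to a fixed compact subset of $\cG$. Hence there is $R$ such that
\begin{equation}\label{eq:core}
\|u(t)\|_{q_c}\le C,\qquad\|u(t)\|_{L^{q_c}(\R^n\setminus B_{R\rho}(\xi))}\le\eps_1 .
\end{equation}
We call $B_{R\rho}(\xi)$ the core.

\subsection{Exterior estimate}

\begin{lemma}\label{lem:ext}
We have $\|u(t)\|_{L^{q_c}(\R^n\setminus B_{\ell/8}(\xi))}\le C\theta(0)^\kappa$ and
\[
\ell^{-2}\int_{B_\ell(\xi)}u^2+\int_{B_\ell(\xi)\setminus B_{\ell/8}(\xi)}(|\nabla u|^2+u^{p+1})\le C\theta^{1/2}\rho^a .
\]
\end{lemma}

\begin{proof}
Write $u_t=\Delta u+Vu+g$, where $V$ is $u^{p-1}$ restricted to the complement of the core and $g$ is $u^p$ restricted to the core. Since $pr<q_c$, H\"older's inequality gives $\|g(s)\|_r\le C\rho(s)^\kappa$. By \eqref{eq:core}, the propagator of $\partial_t-\Delta_\Omega-V$ satisfies Lemma \ref{lem:pot}(i).

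Fix $t$ and write $\ell=\ell(t)$. In Duhamel's formula, let $u_1$ be the contribution of the times $s$ with $t-s\le\ell^2$, and let $u_2$ be the rest. By \eqref{eq:adm}, $\rho(s)\le C(\ell^2+t-s)^{\beta/2}$ and $t\le C\ell_0^2$. Using \eqref{eq:q}, we obtain
\begin{align*}
\|u_1\|_2&\le C\rho^\kappa\int_0^{\ell^2}\tau^{-\frac58}d\tau\le C\ell^{\frac n2-m}\theta^\kappa,\\
\|u_2\|_q&\le C\int_{\ell^2}^\infty\tau^{\frac12((\beta-1)\kappa-m+\frac nq)-1}d\tau\le C\ell^{\frac nq-m}\theta^\kappa,\\
\|u_2\|_{q_c}&\le C\int_0^{C\ell_0^2}\tau^{\frac12(\beta-1)\kappa-1}d\tau\le C\theta(0)^\kappa .
\end{align*}
The contribution of $u_0$ is included in $u_1$ if $t\le\ell^2$, in which case $\ell$ is comparable to $\ell_0$. Otherwise it is included in $u_2$, and then $t\ge c\ell_0^2$. It obeys the same final bounds for small $\ell_0$, because $\|u_0\|_2\le C_\gamma\rho(0)^{\kappa+3/4}$ and $\|u_0\|_r\le C_\gamma\rho(0)^{\kappa+2}$.

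Rescale so that $\ell=1$. On the time interval $[(t-c_0)_+,t]$, the $L^2$ norm of $u$ on each unit ball is at most $C\theta^\kappa$, and $2\kappa=a+1/2$. Cover $\R^n\setminus B_{1/8}(\xi)$ by balls of a small fixed radius whose doubles have bounded overlap and avoid the core during this interval. If $t<c_0$, they also avoid the support of $u_0$. Lemma \ref{lem:pot}(ii) on these balls gives the second assertion. Summing the $q_c$-th powers of its pointwise bounds gives
\[
\|u(t)\|_{L^{q_c}(\R^n\setminus B_{1/8}(\xi))}\le C\sup_{[(t-c_0)_+,t]}(\|u_1\|_2+\|u_2\|_{q_c})\le C\theta(0)^\kappa.\qedhere
\]
\end{proof}

By \eqref{eq:core} and the H\"older and Sobolev inequalities, every Lipschitz function $\psi$ satisfies
\begin{equation}\label{eq:sob}
\int\psi^2u^{p+1}\le C\rho^a\sup_{B_{R\rho}(\xi)}\psi^2+C\eps_1^{p-1}\|\nabla(\psi u)\|_2^2 .
\end{equation}
Take $\psi=\zeta_t$. Since $\cE\le2e_0$, Lemma \ref{lem:ext} yields
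\begin{equation}\label{eq:grad}
\int_{B_\ell(\xi)}(|\nabla u|^2+u^{p+1})\le C\rho^a .
\end{equation}

\subsection{Quasi-monotonicity}
The next proposition is the key to Theorem \ref{th:cusp}. The function $\upsilon(t):=a\beta/\ell(t)$ plays the role of the speed of the ring.

\begin{proposition}\label{pro:mono}
Let $s<t\le s+c_0\ell(s)^2$. Set $F:=\int\zeta_s^2e(u)$ and $\tilde D:=\int\zeta_s^2u_t^2$. Then
\[
\cE(t)+c\rho(s)^{-a}\int_s^t\big(|F'+\upsilon^2F|+|\tilde D-\upsilon^2F|\big)d\tau\le\cE(s)+C\theta(s)^{1/8}.
\]
\end{proposition}

\begin{proof}
Write $\theta=\theta(s)$ and $\zeta=\zeta_s$, and rescale so that $\ell(s)=1$. The spine then has radius $\theta|z|^\beta$. Set $\phi(z):=|z|^{-a\beta}$ and $F_\phi:=\int\phi\zeta^2e(u)$. By Lemma \ref{lem:ext}, $\cE=\theta^{-a}F_\phi+O(\theta^{1/2})$ on $[s,t]$. Put
\[
\cR:=\theta^{1/8}(\theta^a+\tilde D).
\]
By Lemma \ref{lem:ext}, every term below that contains $\nabla\zeta$ is $O(\cR)$. In particular, $F'=-\tilde D+O(\cR)$. Together with \eqref{eq:grad}, this gives
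\begin{equation}\label{eq:R}
\int_s^t\cR\,d\tau\le C\theta^{a+1/8}.
\end{equation}

Fix a time in $[s,t]$, and let $d:=|x-\xi|$. By \eqref{eq:mass},
\[
\|\nabla(d\zeta u)\|_2^2=\int u^2|\nabla(d\zeta)|^2+\int d^2\zeta^2(u^{p+1}-uu_t).
\]
Using \eqref{eq:sob} with $\psi=d\zeta$ and Lemma \ref{lem:ext}, we obtain
\[
\int d^2\zeta^2(|\nabla u|^2+u^{p+1})\le C\theta^{1/4}(\theta^a+\tilde D).
\]
The Cauchy--Schwarz inequality and \eqref{eq:grad} now give
\[
\int d\,\zeta^2\big(|\nabla u|^2+u^{p+1}+|u_t||\nabla u|\big)+\int\zeta^2|uu_t|\le C\cR .
\]
Thus smooth coefficients of these densities may be frozen at $\xi$, with an error $O(\cR)$. From \eqref{eq:mass} with $\psi=\zeta^2$,
\begin{equation}\label{eq:i1}
\int\zeta^2|\nabla u|^2=(2+2m)F+O(\cR).
\end{equation}

For smooth $b(z)$, the field $X:=\zeta^2b(z)(\beta x'/z,1)$ is tangent to the spine. Its flow preserves $\Omega$ in both directions, and so $\cB(X)=0$. With $b$ and $b'$ evaluated at $z=-\ell$, this reads
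\[
b\int\zeta^2u_tu_z=b'\Big(F-\int\zeta^2u_z^2\Big)-\frac{\beta b}\ell\Big((n-1)F-\int\zeta^2|\nabla_{x'}u|^2\Big)+O(\cR).
\]
We take $b=z+\ell$ and then $b=1$. Using \eqref{eq:i1}, we find
\[
\int\zeta^2u_z^2=F+O(\cR),\qquad\int\zeta^2u_tu_z=-\upsilon F+O(\cR).
\]

Since $\phi'(-\ell)=\upsilon\phi(-\ell)$, these identities and \eqref{eq:ene} give
\begin{align*}
F_\phi'&=-\int\phi\zeta^2u_t^2+\phi(-\ell)\upsilon^2F+O(\cR)=-\int\phi\zeta^2(u_t+\upsilon u_z)^2+O(\cR),\\
\tilde D-\upsilon^2F&=\int\zeta^2(u_t+\upsilon u_z)^2+O(\cR).
\end{align*}
The proposition follows by integration, using \eqref{eq:R} and $F'=-\tilde D+O(\cR)$.
\end{proof}

Divide an arbitrary interval $[s,t]$ at the times $s_0:=s$ and $s_{j+1}:=s_j+c_0\ell(s_j)^2$. By \eqref{eq:adm}, $\sum_{i\ge j}\ell(s_i)^2\le C\ell(s_j)^2$ for every $j$, and so
\begin{equation}\label{eq:geo}
\ell(s_j)\le Ce^{-cj}\ell(s).
\end{equation}
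Summing Proposition \ref{pro:mono} and using \eqref{eq:init}, we obtain
\begin{equation}\label{eq:qm}
\cE(t)\le\cE(s)+C\theta(0)^{1/8}\quad(s\le t),\qquad\cE(t)\le e_0+2\gamma .
\end{equation}

\section{Proof of blow-up with bounded critical norm}\label{sec:shoot}

\subsection{Compactness}
Consider a sequence of the above solutions with $\ell_0\to0$, together with admissible times $t_k$. Set
\[
Z_k:=\rho^m(\zeta_{t_k}u)(\xi+\rho\,\cdot\,,t_k).
\]
By Lemma \ref{lem:ext} and \eqref{eq:grad}, $Z_k$ is bounded in $\dot H^1$. The rescaled spines converge locally to the unit cylinder. Along a subsequence, therefore, $Z_k\rightharpoonup U\in\cV$. Moreover, $U\ge0$, $\dist_{L^{q_c}}(U,\cG)\le\eps$, and $\|Z_k-U\|_{q_c}\le2\eps+o(1)$. In particular, $U\ne0$ and
\[
\|Z_k-U\|_{p+1}^{p+1}\le C\eps^{p-1}\sigma_k+o(1),\qquad\sigma_k:=\|\nabla(Z_k-U)\|_2^2 .
\]
The rescaled weight in $\cE$ is bounded above and below on the support of $Z_k$, and it tends to $1$ locally uniformly. Lemma \ref{lem:ext} and the Brezis--Lieb lemma \cite{BL83} give
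\begin{equation}\label{eq:BL}
\begin{gathered}
\cE(t_k)\ge J(U)+c\sigma_k+o(1),\qquad\cI(t_k)\ge I(U)+o(1),\\
\Big|\rho^{-a}\int\zeta_{t_k}^2e(u)-J(U)\Big|\le C\sigma_k+o(1).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:imp}
The parameters $\eps$, $\gamma$ and $\ell_0$ can be chosen so that the following hold for all $|\lambda-1|\le\mu$ and all admissible $t$.
\begin{itemize}
\item[(i)] The last two inequalities in \eqref{eq:adm} are strict.
\item[(ii)] If $\cE(t)\ge e_0-\gamma$, then $\delta(t)<\eps$.
\item[(iii)] If $\cE(t)\le e_0-\gamma/2$, then $\cI(t)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The bound for $\cE$ follows from \eqref{eq:qm}. If all three parameters tend to $0$, the limit $U$ above lies in $\cG$. Then \eqref{eq:qm} and \eqref{eq:BL} force $\sigma_k\to0$. Hence, uniformly in admissible times,
\[
\cE=e_0+o(1),\qquad F=(e_0+o(1))\ell^{a\beta},
\]
where $F$ is as in Proposition \ref{pro:mono}. The function $(F/e_0)^{2/(a\beta)}=(1+o(1))\ell^2$ has derivative
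\[
-2a\beta+o(1)+O\big(\ell^2\rho^{-a}|F'+\upsilon^2F|\big).
\]
By Proposition \ref{pro:mono},
\[
\ell(s)^2-\ell(t)^2-2a\beta(t-s)=o(1)\ell(s)^2
\]
for $t-s\le c_0\ell(s)^2$. By \eqref{eq:geo}, the same holds for all $s\le t$. This proves (i), and we now fix $\eps$.

(ii) Suppose that (ii) fails along a sequence with $\gamma,\ell_0\to0$. By \eqref{eq:qm}, $\cE\to e_0$ uniformly on $[0,t_k]$, and so $\lambda\to1$ by \eqref{eq:init}. Let $\rho=\rho(t_k)$ and $s_k:=(t_k-\rho^2)_+$. Proposition \ref{pro:mono} gives $\int_{s_k}^{t_k}\tilde D=o(\rho^a)$. Thus, after rescaling by $\rho$ about $(\xi(t_k),t_k)$, the time derivatives tend to $0$ in $L^2$ on bounded sets.

Pass to a subsequence along which $(t_k-s_k)/\rho^2$ converges. If the limit is positive, then $U$ solves $-\Delta U=U^p$ in $\{|x'|>1\}$. If the limit is zero, then $U$ is the local limit of the rescaled initial data, and so it is a translate of $W$. In both cases $I(U)=0$, and hence $J(U)\ge e_0$. Now \eqref{eq:BL} shows that $U\in\cG$ and $\sigma_k\to0$. Since $Z_k-U$ vanishes on $\{|x'|\le2^{-\beta}\}$, Lemma \ref{lem:gs} gives $Z_k\to U$ in $L^{q_c}$. By Lemma \ref{lem:ext}, $\delta(t_k)\to0$, a contradiction.

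(iii) Fix $\gamma$, and suppose that (iii) fails along a sequence with $\ell_0\to0$. Then $I(U)\le0$. By $\cI(t_k)=0$, Fatou's lemma and Lemma \ref{lem:gs},
\[
\liminf_{k\to\infty}\cE(t_k)\ge\frac{p-1}{2(p+1)}\int U^{p+1}\ge e_0,
\]
a contradiction.
\end{proof}

\subsection{Completion of proof}

\begin{proof}[Proof of Theorem \ref{th:cusp}]
Call $t_*$ strictly admissible if it is admissible and all inequalities in \eqref{eq:adm} are strict. Let $\Lambda_\pm$ be the set of $\lambda\in[1-\mu,1+\mu]$ for which some strictly admissible $t$ satisfies
\[
\cE(t)<e_0-\gamma,\qquad\pm\cI(t)>0 .
\]
Both sets are relatively open, by continuous dependence on the data. By \eqref{eq:init}, $1\mp\mu\in\Lambda_\pm$ if $\gamma$ is small. The sets are also disjoint. Indeed, once $\cE<e_0-\gamma$, \eqref{eq:qm} keeps $\cE$ below $e_0-\gamma/2$ at later admissible times, and then $\cI$ cannot change sign by Lemma \ref{lem:imp}(iii). Hence some $\lambda$ belongs to neither set. We fix this $\lambda$.

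By Lemma \ref{lem:imp}(iii), $\cE\ge e_0-\gamma$ at all strictly admissible times. Suppose that the supremum $t_*$ of these times is less than $T$. The bound $\delta\le\eps$ implies
\begin{equation}\label{eq:low}
\|u(t)\|_\infty\ge c\rho(t)^{-m},
\end{equation}
so $\ell(t_*)>0$ and $t_*$ is admissible. By Lemma \ref{lem:imp}(i) and (ii), it is strictly admissible. The same then holds for slightly later times, a contradiction.

Thus \eqref{eq:adm} holds on $[0,T)$. It follows that $T\le C\ell_0^2$ and $\sup_t\|u(t)\|_{q_c}\le C$. By the compactness of $\cG$, the $L^{q_c}$ norm of $u$ on every ball of radius $c\rho$ is at most $\eps_1$. Lemma \ref{lem:pot}(ii) then gives
\[
\|u(t)\|_\infty\le C\rho(t)^{-m}+CT^{-m/2}\qquad(T/2<t<T).
\]
Hence $\ell(t)\to0$ as $t\to T$. Letting $t\to T$ in \eqref{eq:adm}, we see that $\ell(s)^2$ is comparable to $T-s$. Together with \eqref{eq:low}, this gives the stated rate. Finally, \eqref{eq:core} and Lemma \ref{lem:pot}(ii) show that $u$ stays bounded away from the origin.
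\end{proof}

\appendix

\section{Backward uniqueness}
A Lipschitz epigraph need not contain a half-space, so the theorem of \cite{ESS03} does not apply directly. We follow its Carleman approach, with a weight depending only on $z$ and time. The boundary term then has a favorable sign.

\begin{lemma}\label{lem:BU}
Let $G$ be $\R^n$ or a Lipschitz epigraph $\{z>f(x')\}$. Let $U$ be a bounded weak solution of $U_t-\Delta U=VU$ in $(G\cap\{z>R\})\times(t_0,t_1)$, where $V$ is bounded and $U=0$ on $\partial G$. If $U(t_1)=0$, then for each $t_2\in(t_0,t_1)$ there is $R'$ such that $U=0$ for $z>R'$ and $t_2<t<t_1$.
\end{lemma}

\begin{proof}
We may assume $R=0$. Fix $S$ with $t_1-t_2<S<t_1-t_0$. Let $\chi(z)$ be smooth, equal to $0$ for $z\le1$ and to $1$ for $z\ge2$. Set
\[
v(x,s):=\chi(z)e^{-\sqrt{1+|x|^2}}\,U(x,t_1-s).
\]
By Caccioppoli's inequality,
\[
|v_s+\Delta v|\le C_0(|v|+|\nabla v|)+g\quad\text{in }G\times(0,S),
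\]
where $g\in L^2$ is supported in $\{z\le2\}$. By maximal regularity in $L^2$, we have $v_s,\Delta v\in L^2$ and $v\in C([0,S];H_0^1(G))$. Also $v(0)=0$.

Let $\psi$ be smooth and nondecreasing, with $\psi(z)=z$ for $|z|\le1$ and $\psi'(z)=0$ for $|z|\ge2$. For large $A$, $\lambda$ and $k$, chosen in this order, put
\[
h(s):=e^{-As}-e^{-AS},\qquad\phi:=\lambda h(s)\,k\psi(z/k),\qquad Q:=\phi_z^2-\phi_s .
\]
On $\{z\ge1\}$, we then have
\[
Q\ge1,\qquad|\phi_{zz}|+|\phi_{zzzz}|\le1,\qquad\phi_{ss}-4\phi_z\phi_{zs}\ge AQ .
\]
With $w:=e^\phi v$, we have $e^\phi(v_s+\Delta v)=L_1w+L_2w$, where
\[
L_1:=\Delta+Q,\qquad L_2:=\partial_s-2\phi_z\partial_z-\phi_{zz}.
\]
Since $\phi_z\ge0$, Lemma \ref{lem:poh} applies to $X=(0,\phi_z)$. Integrating by parts in the remaining terms, we find
\begin{align*}
2\iint L_1w\,L_2w&\ge\iint\Big(4\phi_{zz}w_z^2+(\phi_{ss}-4\phi_z\phi_{zs}+4\phi_z^2\phi_{zz}-\phi_{zzzz})w^2\Big)\\
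&\qquad-\|\nabla v(S)\|_2^2\\
&\ge\iint\big((A-5)Qw^2-4|\nabla w|^2\big)-\|\nabla v(S)\|_2^2 .
\end{align*}
Moreover, $\iint|\nabla w|^2=\iint(Qw^2-wL_1w)$ and $e^{2\phi}|\nabla v|^2\le2|\nabla w|^2+2Qw^2$. If $A$ is large in terms of $C_0$, all lower order terms are absorbed by $\iint((L_1w)^2+AQw^2)$. This leaves
\[
\iint w^2\le Ce^{4\lambda}\iint g^2+C\|\nabla v(S)\|_2^2 .
\]
Let $k\to\infty$ and then $\lambda\to\infty$. We obtain $v=0$ wherever $h(s)z>2$.
\end{proof}

\section{Regularity estimates}

\begin{lemma}\label{lem:pot}
Let $1<r<q<\infty$. There are $\eps_1,C>0$, independent of $\Omega$, such that the following hold.
\begin{itemize}
\item[(i)] Let $V$ be bounded with $\sup_t\|V(t)\|_{n/2}\le\eps_1^{p-1}$. For $r\le r_1\le r_2\le q$, the propagator of $\partial_t-\Delta_\Omega-V$ maps $L^{r_1}$ to $L^{r_2}$ with norm at most $C(t-s)^{-\frac n2(1/r_1-1/r_2)}$.
\item[(ii)] If a solution satisfies $\|u(s)\|_{L^{q_c}(B_{2\varrho}(x_0))}\le\eps_1$ for $t-4\varrho^2<s\le t$, then
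\[
\sup_{B_\varrho(x_0)}u(t)^2+\varrho^{2-n}\int_{B_\varrho(x_0)}|\nabla u(t)|^2\le C\varrho^{-n-2}\int_{t-4\varrho^2}^t\int_{B_{2\varrho}(x_0)}u^2 .
\]
If $u_0=0$ on $B_{2\varrho}(x_0)$, then $u$ may be extended by zero to $s<0$ here.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Test the linear equation with $|v|^{k-2}v$, where $r\le k\le q$. Sobolev's inequality absorbs the potential, and so $\frac d{dt}\|v\|_k^k\le-c\|v\|_{nk/(n-2)}^k$. Thus $\|v\|_{r_1}$ is nonincreasing. Taking $k=r_2$ and interpolating with $L^{r_1}$ gives the decay estimate.

(ii) Let $\varrho=1$. The same test functions with cutoffs allow finitely many steps of Moser's iteration. These bound $u$ in $L^\infty_tL^{2q_c}_x$ on a smaller cylinder, and so $|u|^{p-1}$ is bounded in $L^\infty_tL^n_x$ there. For potentials in this class, a nonnegative subsolution is locally bounded by its $L^2$ norm \cite[Chapter III, Section 8]{LSU68}. Applied to $|u|$, this gives the pointwise bound. Then \eqref{eq:mass} bounds the space-time integral of $|\nabla u|^2$, and \eqref{eq:ene}, with an additional cutoff in time, bounds its value at time $t$.
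\end{proof}

\section{Ground states outside a cylinder}

\begin{lemma}\label{lem:gs}
The space $\cV$ embeds continuously in $L^k$ for $2^*\le k<\infty$. We have $e_0>0$, and $\cG$ is nonempty and compact in $\cV$ up to vertical translations. If $0\ne U\in\cV$ and $I(U)\le0$, then $\frac{p-1}{2(p+1)}\int|U|^{p+1}\ge e_0$.
\end{lemma}

\begin{proof}
Divide $\{|x'|>1\}$ into the rings
\[
A_{ij}:=\{2^j<|x'|\le2^{j+1},\ i2^j<z\le(i+1)2^j\},\qquad i\in\mathbf Z,\ j\ge0 .
\]
The two-dimensional Sobolev inequality in the variables $(|x'|,z)$ and scaling give
\[
\|U\|_{L^k(A_{ij})}\le C2^{-jn(1/2^*-1/k)}\alpha_{ij},\qquad\alpha_{ij}:=\|\nabla U\|_{L^2(A_{ij})}+\|U\|_{L^{2^*}(A_{ij})}.
\]
Since $\sum\alpha_{ij}^{2^*}\le C\|\nabla U\|_2^{2^*}$, the embedding follows. Let $S>0$ be the infimum of $\|\nabla U\|_2^2/\|U\|_{p+1}^2$ over $\cV$. Then $e_0=\frac{p-1}{2(p+1)}S^{(p+1)/(p-1)}$, which also gives the last assertion.

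Let $U_l$ be a minimizing sequence for $S$ with $\|U_l\|_{p+1}=1$. By the above,
\[
1\le C\sup_{i,j}\|U_l\|_{L^{p+1}(A_{ij})}^{p+1-2^*}.
\]
Because $p+1>2^*$, only boundedly many values of $j$ can contribute to this supremum. After vertical translations, local compactness gives a subsequence with a weak limit $U\ne0$. Put $\tau:=\|U\|_{p+1}^{p+1}$. The Brezis--Lieb lemma gives $1\ge\tau^{2/(p+1)}+(1-\tau)^{2/(p+1)}$, so $\tau=1$. Thus $U$ is a minimizer and the convergence is strong. Since $|U|$ is also a minimizer, the lemma follows.
\end{proof}

\end{document}
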